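\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\bE}{\mathbf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\Ima}{Im}

\begin{document}
\title[Optimal decorrelation estimates]{Optimal decorrelation estimates for tight binding models in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the lattice Hamiltonian with off-diagonal disorder and the Anderson model on a large periodic cube of $\Z^d$. We prove that the probability of having eigenvalues near two distinct energies is at most a constant times the product of the two Wegner bounds. The dimension is arbitrary, localization is not assumed, and there is no logarithmic loss. The same holds for $n\ge3$ energies, provided that in the first model the bond weights are bounded below. As a consequence, in the localized regime, the local level statistics near distinct energies are asymptotically independent in every dimension.
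\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

We study two random operators on $\ell^2(\Z^d)$, $d\ge1$. The first is the Hamiltonian with off-diagonal disorder, or \emph{bond model},
\begin{equation}\label{eq:bond}
(H_\omega u)(x)=\sum_{y\sim x}\omega_{xy}\,\big(u(x)-u(y)\big),
\end{equation}
where $y$ runs over the nearest neighbours of $x$ and $\omega_{xy}=\omega_{yx}$. The second is the \emph{Anderson model}
\begin{equation}\label{eq:and}
(H_\omega u)(x)=\sum_{y\sim x}u(y)+\omega_xu(x).
\end{equation}
The random variables are i.i.d.\ with a bounded density $\rho$, supported in $[0,\beta_0]$ for \eqref{eq:bond} and in $[-\beta_0,\beta_0]$ for \eqref{eq:and}.

Let $\Lambda=\Lambda_L=[-L,L]^d\cap\Z^d$. We write $H_\omega(\Lambda)$ for the operator on $\Lambda$ with periodic boundary conditions, and $N_\Lambda(I)$ for the number of its eigenvalues in a set $I$. The local level statistics near an energy $E$ is the point process
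\[
\Xi^E_\Lambda=\sum_{\lambda}\delta_{|\Lambda|(\lambda-E)},
\]
where $\lambda$ runs over the eigenvalues of $H_\omega(\Lambda)$. In the localized regime, at energies where the density of states is positive, it converges to a Poisson process. This is due to Minami \cite{Min} for \eqref{eq:and} and to Miao \cite{Miao} for \eqref{eq:bond} with $E>0$.

To compare the limits at two energies $E\ne E'$, one needs a \emph{decorrelation estimate}, that is, a bound on
\[
\PP_{l,L}=\PP\left(
\begin{Bmatrix}
\sigma(H_\omega(\Lambda_l))\cap(E+L^{-d}(-1,1))\neq\emptyset\\
\sigma(H_\omega(\Lambda_l))\cap(E'+L^{-d}(-1,1))\neq\emptyset
\end{Bmatrix}\right).
\]
If the two events were independent, Wegner's estimate would give $C(l/L)^{2d}$. The known bounds are weaker. They are proved for energies in the localized regime and for $l$ of order $L^\alpha$, $0<\alpha<1$.

For \eqref{eq:and} with $d=1$, Klopp \cite{K} obtained $C(l/L)^2e^{(\log L)^\beta}$ for any $\beta\in(1/2,1)$. Trinh \cite{T} proved the same bound for \eqref{eq:bond} with $d=1$, when the weights are bounded below or are exponentially unlikely to be small. Shirley \cite{S} treated other one-dimensional models, with a smaller power of $L^{-1}$. For \eqref{eq:and} with $d\ge2$, the estimate of \cite{K} requires $|E-E'|>2d$ and loses a power of $\log L$. Hislop, Krishna and Shirley \cite{HKS} extended it to potentials of higher rank, for $|E-E'|>4d$.

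Our main result removes the loss, the localization hypothesis and the restrictions on $d$ and $|E-E'|$. It also applies to any number of energies.

\begin{theorem}\label{T:main}
Let $d\ge1$ and $n\ge2$. There exist $L_0$ and $p$, depending only on $d,n,\beta_0$, and $C$, depending also on $\|\rho\|_\infty$, with the following property.

Let $\theta\in(0,1]$ and let $I_1,\dots,I_n$ be Borel sets at mutual distances at least $\theta$. For the bond model, assume that $I_k\subset[\theta,\infty)$ for all $k$ and, if $n\ge3$, that $\rho$ is supported in $[\theta,\beta_0]$. Then, for $\Lambda=\Lambda_L$ with $L\ge L_0$,
\begin{equation}\label{eq:main}
\EE\Big(\prod_{k=1}^nN_\Lambda(I_k)\Big)\le C\theta^{-p}\prod_{k=1}^n\big(|I_k|\,|\Lambda|\big).
\end{equation}
\end{theorem}

Taking $n=2$ and the cube $\Lambda_l$ gives the following bound, for every density $\rho$ as above.

\begin{corollary}\label{C:two}
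Let $d\ge1$ and $E\ne E'$, with $E,E'>0$ for the bond model. There is $C>0$ such that, for $L$ large and all $l\ge L_0$,
\[
\PP_{l,L}\le C\,(l/L)^{2d}.
\]
\end{corollary}

The dependence of \eqref{eq:main} on $|\Lambda|$ and on the $|I_k|$ is optimal. Indeed, for fixed intervals that are charged by the density of states, the left side is at least $c|\Lambda|^n$ when $L$ is large. Cut each interval into $m$ equal pieces. For some choice of one piece in each, the left side is at least $c(|\Lambda|/m)^n$.

Aizenman and Warzel \cite{AW} showed that a bound of the form \eqref{eq:main} fails for $2\times2$ matrices, and asked whether the singularity behind this is rounded off when there are more random variables. Theorem \ref{T:main} shows that it is, on large periodic cubes and for separated energies. We do not know whether the constant can be chosen independent of the distances between the $I_k$. The lower bound on the weights cannot be dropped for all $n$; see Section \ref{S:lower}.

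In the localized regime, whose definition is recalled in Section \ref{S:pre}, we obtain the following consequence.

\begin{theorem}\label{T:indep}
Let $d\ge1$ and let $E_1,\dots,E_n$ be distinct energies in the localized regime of \eqref{eq:bond} or \eqref{eq:and}. For all non-negative $h_1,\dots,h_n\in C_c(\R)$,
\[
\lim_{L\to\infty}\Big[\EE\prod_{k=1}^ne^{-\Xi_\Lambda^{E_k}(h_k)}-\prod_{k=1}^n\EE\, e^{-\Xi_\Lambda^{E_k}(h_k)}\Big]=0 .
\]
In particular, if each $\Xi^{E_k}_\Lambda$ converges to a Poisson process, then they converge jointly to independent Poisson processes.
\end{theorem}

For \eqref{eq:and}, this settles the case $d\ge2$, $|E-E'|\le2d$ left open in \cite{K}. Independence in that case is also stated, at large disorder, in the preprint \cite{Kr}. The argument there uses Minami's estimate for a union of two distant intervals. Minami's estimate concerns a single interval, and its extension to such a union is itself a decorrelation estimate.

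As in \cite{AW,K}, we change variables from $n$ of the random variables to the $n$ eigenvalues. The difficulty is that the gradients of the eigenvalues may be almost linearly dependent. For $d=1$ and $n=2$, Klopp and Trinh showed that this imposes many constraints on $\omega$, and they compared these constraints with the number of sign patterns in a box of size $\log L$. We work instead in cubes of \emph{fixed} size. A count of transcendence degrees shows that an exact linear relation in such a cube forces a polynomial in $\omega$ to vanish. The \L ojasiewicz inequality makes this quantitative, with a small exponent. Using several disjoint cubes then raises the exponent as much as we need. The outcome is Lemma \ref{L:main}.

\medskip
\noindent\textbf{Notation.} An \emph{index} $a$ is a bond $(x,x+e_i)$ for \eqref{eq:bond} and a site $x$ for \eqref{eq:and}. In both cases we put $x(a)=x$. For a scalar or vector-valued function $u$, we set $u_a=u(x+e_i)-u(x)$ in the first case and $u_a=u(x)$ in the second. The set of indices of the torus $\Lambda$ is $\cA$. The cube $[-r,r]^d\cap\Z^d$, without periodic identification, is $B_r$, and $S_r=B_r\setminus B_{r-2}$. We write $a\subset B$ if the site, or both ends of the bond, lie in $B$.

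\section{Preliminaries}\label{S:pre}

The spectrum of $H_\omega(\Lambda)$ lies in $[-\beta_1,\beta_1]$, where $\beta_1=4d(1+\beta_0)$. It is almost surely simple, because the discriminant of the characteristic polynomial is a non-zero polynomial in $\omega$. To see that it is non-zero, take widely spaced $\omega_x$ in \eqref{eq:and}. In \eqref{eq:bond}, take weight $1$ along a Hamiltonian path and $0$ elsewhere.

If $E$ is a simple eigenvalue with real normalized eigenvector $u$, then $\partial E/\partial\omega_a=u_a^2$. Moreover,
\begin{equation}\label{eq:mass}
\sum_{a\in\cA}u_a^2\ge E/\beta_0\ \text{ for \eqref{eq:bond}},\qquad \sum_{a\in\cA}u_a^2=1\ \text{ for \eqref{eq:and}},
\end{equation}
since $E=\sum_a\omega_au_a^2$ in the first case.

Given disjoint Borel sets $I_1,\dots,I_n$, let $\mathcal T$ be the random set of tuples $\bE=(E_1,\dots,E_n)$ of eigenvalues of $H_\omega(\Lambda)$ with $E_k\in I_k$. For $\ba=(a_1,\dots,a_n)\in\cA^n$, put
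\[
J_\ba(\bE)=\det\big(\partial E_k/\partial\omega_{a_i}\big)_{k,i=1}^n .
\]
The next lemma is the multi-parameter spectral averaging of \cite{AW}. We include the proof, since we also need it for \eqref{eq:bond}.

\begin{lemma}\label{L:avg}
Let $n\ge1$. If the event $\cB$ does not depend on $\omega_{a_1},\dots,\omega_{a_n}$, then
\[
\EE\Big(\mathbf 1_\cB\sum_{\bE\in\mathcal T}|J_\ba(\bE)|\Big)\le n^n\|\rho\|_\infty^n\,\PP(\cB)\prod_{k=1}^n|I_k| .
\]
\end{lemma}

\begin{proof}
We may assume that the $a_i$ are distinct. Fix all variables except $t=(\omega_{a_1},\dots,\omega_{a_n})$. By the area formula, the integral of $\sum_{\bE}|J_\ba(\bE)|$ over those $t$ for which the spectrum is simple equals $\int_{I_1\times\dots\times I_n}m(\lambda)\,d\lambda$. Here $m(\lambda)$ is the number of such $t$ for which $\lambda\in\mathcal T$ and $J_\ba(\lambda)\ne0$.

Each of these $t$ is a non-degenerate solution of the system $\det(H_\omega(\Lambda)-\lambda_k)=0$, $1\le k\le n$. Every variable multiplies an operator of rank one, so the equations have degree at most $n$ in $t$. B\'ezout's theorem gives $m(\lambda)\le n^n$. It remains to bound the density of $t$ by $\|\rho\|_\infty^n$ and to integrate over the other variables.
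\end{proof}

For $n=1$, summing over $a$ and using \eqref{eq:mass} gives Wegner's estimate
\begin{equation}\label{eq:wegner}
\EE N_\Lambda(I)\le C\theta^{-1}|I|\,|\Lambda|,\qquad 0<\theta\le1,
\end{equation}
where $I\subset[\theta,\infty)$ in the case of the bond model.

We will use three standard facts about polynomials.
\begin{itemize}
\item[(F1)] A projection of a semi-algebraic set is semi-algebraic \cite[Theorem 2.2.1]{BCR}. A semi-algebraic subset of $\R^N$ with empty interior lies in the zero set of a non-zero polynomial.
\item[(F2)] (\L ojasiewicz inequality, \cite[Corollary 2.6.7]{BCR}.) Let $f,g$ be continuous semi-algebraic functions on a compact semi-algebraic set. If $g$ vanishes wherever $f$ does, then $|g|^m\le C|f|$ for some $m,C\ge1$.
\item[(F3)] If $P$ is a non-zero polynomial, there is $\kappa>0$ such that, in any fixed cube, the set $\{|P|\le t\}$ has Lebesgue measure at most $Ct^\kappa$ for all $t>0$ (see \cite{CW}).
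\end{itemize}

Finally, let $G_\Lambda(x,y;z)$ be the kernel of $(H_\omega(\Lambda)-z)^{-1}$. An energy $E$, with $E>0$ for the bond model, is in the \emph{localized regime} if there are $\tau\in(0,1)$ and $C,\gamma>0$ such that
\begin{equation}\label{eq:loc}
\EE|G_{\Lambda_L}(x,y;z)|^\tau\le Ce^{-\gamma|x-y|}
\end{equation}
for all large $L$, all $x,y\in\Lambda_L$ and all non-real $z$ in a fixed neighbourhood of $E$. Here $|x-y|$ is the distance on the torus. This is the usual fractional moment bound; see \cite{ASFH}. It is used only in Section \ref{S:indep}.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

We identify $\bE=(E_1,\dots,E_n)$ with the corresponding diagonal matrix. Given signs $s\in\{\pm1\}^n$, define for $j\ge0$ and $X,Y\in\R^n$
\[
Q_j(X,Y)=\sum_{k=1}^ns_kE_k^jX_kY_k,\qquad Q_j(X)=Q_j(X,X).
\]
A linear relation between the gradients of $n$ eigenvalues can be written as $Q_0(U_a)=0$ for all $a$, where the components of $U$ are multiples of the eigenvectors. This motivates the following definition.

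\begin{definition}\label{D:loc}
A \emph{local solution} on $B_R$ with parameter $\theta\in[0,1]$ is a quadruple $(\omega,\bE,s,U)$, with $s\in\{\pm1\}^n$, such that:
\begin{enumerate}
\item $\omega=(\omega_a)_{a\subset B_R}$ has entries in $[0,\beta_0]$ for \eqref{eq:bond}, in $[-\beta_0,\beta_0]$ for \eqref{eq:and};
\item $|E_k|\le\beta_1$, and $|E_k-E_{k'}|\ge\theta$ for $k\ne k'$;
\item for \eqref{eq:bond}, all $E_k\ge\theta$ and, if $n\ge3$, all $\omega_a\ge\theta$;
\item $U:B_R\to\R^n$ satisfies $|U|\le1$ on $B_R$ and $H_\omega U=\bE U$ on $B_{R-1}$.
\end{enumerate}
Its \emph{defect} is $\dft(U)=\max_{a\subset B_R}|Q_0(U_a)|$. It is \emph{degenerate} if $\theta>0$ and $\dft(U)=0$.
\end{definition}

The key lemma says that a small defect is very unlikely, whatever values are given to $n$ prescribed variables.

\begin{lemma}\label{L:main}
There exist $R$ and $p$, depending only on $d,n,\beta_0$, and $C$, depending also on $\|\rho\|_\infty$, with the following property. For all $\theta,\eta\in(0,1]$ and every set $F$ of at most $n$ indices, there is an event $\cB$ such that:
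\begin{enumerate}
\item $\cB$ depends only on the variables $\omega_a$ with $a\subset B_R$ and $a\notin F$;
\item $\PP(\cB)\le C\theta^{-p}\eta^{2n}$;
\item $\omega\in\cB$ for every local solution on $B_R$ with parameter $\theta$ such that $\max_{B_1}|U|\ge\theta$ and $\dft(U)\le\eta$.
\end{enumerate}
\end{lemma}

We postpone its proof and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $L_0=R+1$, so that the cubes $x+B_R$ embed in the torus. We have to bound $\EE(\#\mathcal T)$. For $\bE\in\mathcal T$, let $u_1,\dots,u_n$ be the real normalized eigenvectors, let $g_k(a)=\partial E_k/\partial\omega_a$, and put
\[
D(\bE)=\sum_{\ba\in\cA^n}|J_\ba(\bE)| .
\]
In Steps 1--3 we fix $\delta\in(0,1]$ and a tuple with $D(\bE)\le\delta$, and we set $\eta=\delta^{1/n}$.

\smallskip
\noindent\emph{Step 1: an approximate linear relation.}
Let $\epsilon$ be the minimum of $\|\sum_kc_kg_k\|_1$ over $\|c\|_1=1$. Let $D_k$ be defined like $D$, using only $g_1,\dots,g_k$, and let $D_0=1$. For fixed $a_1,\dots,a_{k-1}$, the $k\times k$ determinant is a linear combination of $g_1(a_k),\dots,g_k(a_k)$. Its last coefficient is the $(k-1)\times(k-1)$ determinant. Summing first over $a_k$ gives $D_k\ge\epsilon D_{k-1}$. Hence $\epsilon^n\le D(\bE)$ and $\epsilon\le\eta$.

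Take a minimizing $c$, write $c_k=s_k|c_k|$ and set $U=(|c_k|^{1/2}u_k)_{k\le n}$. Then
\[
\sum_{x\in\Lambda}|U(x)|^2=1,\qquad\sum_{a\in\cA}|Q_0(U_a)|\le\eta .
\]
Define a measure on $\cA$ by $\mu(a)=|U_a|^2=\sum_k|c_k|g_k(a)$. By \eqref{eq:mass}, we have $\mu(\cA)\ge\mu_0:=\theta/(1+\beta_0)$.

\smallskip
\noindent\emph{Step 2: passing to local solutions.}
Put
\[
w(a)=\sum_{x\in x(a)+B_R}|U(x)|^2+\frac1\eta\sum_{a'\subset x(a)+B_R}|Q_0(U_{a'})| ,
\]
so that $\sum_aw(a)\le2d|B_R|$. Let $T=4d|B_R|/\mu_0$, and let $\mathcal G$ be the set of $a$ with $\mu(a)>0$ and $w(a)\le T\mu(a)$. The complement of $\mathcal G$ has measure at most $\mu_0/2$. Thus $\mu(\mathcal G)\ge\mu(\cA)/2$.

For $a\in\mathcal G$, consider $V=(T\mu(a))^{-1/2}U(x(a)+\cdot)$ on $B_R$. With the translated variables, it is a local solution with parameter $1/T\le\theta$. It satisfies
\[
\dft(V)\le\eta,\qquad\max_{B_1}|V|\ge\frac1{2\sqrt T}\ge\frac1T .
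\]
For $\ba\in\cA^n$, let $\cB_{\ba,\delta}$ be the event of Lemma \ref{L:main} for the cube $x(a_1)+B_R$, the parameters $1/T$ and $\eta$, and $F=\{a_1,\dots,a_n\}$. It does not depend on $\bE$, nor on $\omega_{a_1},\dots,\omega_{a_n}$. We have
\begin{equation}\label{eq:B}
\PP(\cB_{\ba,\delta})\le C\theta^{-p}\delta^2,\qquad\text{and}\qquad a_1\in\mathcal G\ \Longrightarrow\ \omega\in\cB_{\ba,\delta}.
\end{equation}

\smallskip
\noindent\emph{Step 3: the set $\mathcal G$ carries a fixed part of $D$.}
Since $\mu$ is a linear combination of the $g_k$, the determinant with rows $\mu,g_1,\dots,g_n$ and columns $a_0,\dots,a_n$ vanishes. Expanding it along the first row gives
\[
\mu(a_0)\,|J_{(a_1,\dots,a_n)}|\le\sum_{i=1}^n\mu(a_i)\,|J_{(a_0,\dots,\widehat{a_i},\dots,a_n)}| .
\]
Sum over $a_0\in\mathcal G$ and $a_1,\dots,a_n\in\cA$, and divide by $\mu(\mathcal G)$. By \eqref{eq:B},
\begin{equation}\label{eq:exch}
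D(\bE)\le2n\sum_{\ba:\,a_1\in\mathcal G}|J_\ba(\bE)|\le2n\sum_{\ba\in\cA^n}\mathbf 1_{\cB_{\ba,\delta}}|J_\ba(\bE)| .
\end{equation}

\smallskip
\noindent\emph{Step 4: summation.}
If $D(\bE)=0$ for some tuple, Step 2 shows that $\omega\in\bigcup_\ba\cB_{\ba,\delta}$ for every $\delta$. By \eqref{eq:B}, this has probability zero. Every other tuple satisfies either $D(\bE)>1$, or $\delta/2<D(\bE)\le\delta$ for some $\delta\in\{1,\frac12,\frac14,\dots\}$. Therefore, by \eqref{eq:exch}, almost surely
\[
\#\mathcal T\le\sum_{\ba\in\cA^n}\Big(1+\sum_\delta\frac{4n}\delta\,\mathbf 1_{\cB_{\ba,\delta}}\Big)\sum_{\bE\in\mathcal T}|J_\ba(\bE)| .
\]
Lemma \ref{L:avg} and \eqref{eq:B} now give
\[
\EE(\#\mathcal T)\le\big(nd\|\rho\|_\infty|\Lambda|\big)^n\Big(1+4nC\theta^{-p}\sum_\delta\delta\Big)\prod_{k=1}^n|I_k| ,
\]
which is \eqref{eq:main}.
\end{proof}

The proof of Lemma \ref{L:main} rests on two lemmas about degenerate solutions.

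\begin{lemma}\label{L:shell}
If a degenerate local solution on $B_R$ vanishes on $S_r$, where $2\le r\le R$, then it vanishes on $B_r$.
\end{lemma}

\begin{proof}
Extend $U|_{B_r}$ by zero, and put $\omega_a=\beta_0$ for $a\not\subset B_r$. Since $U=0$ on $S_r$, the relations $H_\omega U=\bE U$ and $Q_0(U_a)=0$ now hold on all of $\Z^d$. Suppose that $U\ne0$, and let $z$ be a point of its support with $z_1$ maximal.

The equation at $z+e_1$ reads $U(z)=0$ for \eqref{eq:and} and $\omega_{z,z+e_1}U(z)=0$ for \eqref{eq:bond}. This is a contradiction, except for the bond model with $n=2$, where weights may vanish. In that case, if $s_1=s_2$, then all $U_a$ vanish and $U=0$. If $s_1\ne s_2$, then $U=0$ by Lemma \ref{L:zero} below.
\end{proof}

\begin{lemma}\label{L:poly}
There exist $R_0$ and a non-zero polynomial $P$ in the variables $(\omega_a)_{a\subset B_{R_0}}$ such that $P(\omega)=0$ for every degenerate local solution on $B_{R_0}$ with $U(0)\ne0$.
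\end{lemma}

\begin{proof}
Set $c=(4d(2n)^d)^{-1}$ and $\epsilon=c/(2n)$. Choose integers $r_0$, and then $i_0$, such that
\[
\lfloor r_0/2\rfloor>2n/c,\qquad(1+\epsilon)^{i_0}>|B_{R_0}|,\quad\text{where } R_0=r_0+i_0(n+1).
\]
The set of $\omega$ occurring in the statement is semi-algebraic. Points whose coordinates are algebraically independent over $\mathbb Q$ are dense. By (F1), it suffices to show that no such point occurs. So assume that we have a degenerate local solution with $U(0)\ne0$ and with algebraically independent $\omega_a$. In particular, no $\omega_a$ vanishes.

\smallskip
\noindent\emph{Step 1: a cube with few boundary data.}
Let $M(r)$ be the number of $x\in B_r$ with $U(x)\ne0$. By Lemma \ref{L:shell}, $M(r)\ge\lfloor r/2\rfloor$. By the choice of $i_0$, there is $r=r_0+i(n+1)$, with $1\le i\le i_0$, such that
\[
M(r)\le(1+\epsilon)M,\qquad\text{where } M:=M(r-n-1)>2n/c .
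\]
Thus $U$ is non-zero at no more than $\epsilon M$ points of $S_r$. Let $\K\subset\R$ be the field generated by the $E_k$ and the components of $U$ on $S_r$. Then
\begin{equation}\label{eq:trdeg}
\operatorname{trdeg}_{\mathbb Q}\K\le n+n\epsilon M<cM .
\end{equation}
We will find at least $cM$ independent algebraic relations over $\K$ between the $\omega_a$.

\smallskip
\noindent\emph{Step 2: pivots.}
Let $e\in\{\pm e_1,\dots,\pm e_d\}$. For the bond model, define the flux $\Phi_e(x)=\omega_{x,x+e}(U(x+e)-U(x))$. We call $(x,e)$ a \emph{pivot} if, for some $j\ge1$,
\begin{align}
Q_{j-1}(U(x+e))&=0,& Q_{j-1}(U(x),U(x+e))&\ne0&&\text{for \eqref{eq:and}},\label{eq:pivA}\\
Q_{2j-2}(\Phi_e(x+e))&=0,& Q_{2j}(\Phi_e(x))&\ne0&&\text{for \eqref{eq:bond}}.\label{eq:pivB}
\end{align}
We claim that for every $z\in B_{r-n-1}$ with $U(z)\ne0$ there is a pivot $(x,e)$ with $|x-z|_1\le n-1$.

\emph{Anderson model.} Consider the pairs $(x,j)$ with $j\ge0$, $|x-z|_1+j\le n-1$ and $Q_j(U(x))\ne0$. There is one with $x=z$, because the Vandermonde matrix of the $E_k$ is invertible. Take a pair with $j$ minimal. The defect is zero, so $j\ge1$. By minimality, $Q_{j-1}(U)$ vanishes at $x$ and at its neighbours. The equation at $x$ gives
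\[
0\ne Q_j(U(x))=Q_{j-1}(U(x),\bE U(x))=\sum_eQ_{j-1}(U(x),U(x+e)) ,
\]
so \eqref{eq:pivA} holds for some $e$.

\emph{Bond model.} Since $\sum_e\Phi_e(z)=-\bE U(z)\ne0$, we can fix $e$ with $\Phi_e(z)\ne0$. Consider the pairs $(i,j)$ of non-negative integers with $i+j\le n-1$ and $Q_{2j}(\Phi_e(z+ie))\ne0$. There is one with $i=0$, because the $E_k^2$ are distinct. Take a pair with $j$ minimal. Again $j\ge1$, and \eqref{eq:pivB} holds at $x=z+ie$. This proves the claim.

Each pivot arises from at most $(2n)^d$ points $z$. Sort the pivots according to $e$ and to the parity of $x_1+\dots+x_d$. We obtain a direction $e$ and a set $X\subset B_{r-2}$ such that $|X|\ge cM$, no two points of $X$ are neighbours, and $(x,e)$ is a pivot for all $x\in X$. By symmetry we may assume that $e=e_1$.

\smallskip
\noindent\emph{Step 3: each pivot gives a relation.}
Let $\K_t$ be the field generated over $\K$ by the $\omega_a$ with $a\subset B_r\cap\{y_1\le t\}$. To each $x\in X$ we attach a set $b(x)$ of variables, called its block.

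\emph{Anderson model.} For $y\in B_{r-2}$, solve the equation at $y-e_1$ for $U(y)$. By induction on $y_1$, we get $U(y)\in\K_{y_1-1}^n$ for all $y\in B_r$. For $x\in X$, the equation at $x$ therefore reads
\[
U(x+e_1)=W-\omega_xU(x),\qquad\text{with } W,\,U(x)\in\K_{x_1-1}^n .
\]
By \eqref{eq:pivA}, the polynomial $t\mapsto Q_{j-1}(W-tU(x))$ vanishes at $\omega_x$ and has non-zero derivative there. So $\omega_x$ is algebraic over $\K_{x_1-1}$. We put $b(x)=\{\omega_x\}$.

\emph{Bond model.} Write $\Phi=\Phi_{e_1}$, and write $y'\approx y$ if $y'\sim y$ and $y_1'=y_1$. The equation at $y\in B_{r-1}$ and the definition of $\Phi$ give
\begin{equation}\label{eq:rec}
\begin{aligned}
\Phi(y)&=\Phi(y-e_1)+\sum_{y'\approx y}\omega_{yy'}\big(U(y)-U(y')\big)-\bE U(y),\\
U(y+e_1)&=U(y)+\Phi(y)/\omega_{y,y+e_1}.
\end{aligned}
\end{equation}
By induction on $y_1$, we get $U(y)\in\K_{y_1}^n$ for $y\in B_r$ and $\Phi(y)\in\K_{y_1}^n$ for $y\in B_{r-1}$. Let $x\in X$ and $x'=x+e_1$, and put
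\[
b(x)=\{\omega_{xx'}\}\cup\{\omega_{x'y}:y\approx x'\}.
\]
By \eqref{eq:rec},
\begin{align*}
\omega_{xx'}\Phi(x')={}&\Big(\sum_{y\approx x'}\omega_{x'y}-\bE\Big)\big(\omega_{xx'}U(x)+\Phi(x)\big)\\
&+\omega_{xx'}\Big(\Phi(x)-\sum_{y\approx x'}\omega_{x'y}U(y)\Big).
\end{align*}
Regard the right side as a polynomial in the variables of $b(x)$. By the second line of \eqref{eq:rec}, its coefficients lie in the field
\begin{equation}\label{eq:field}
\K_{x_1}\big(\omega_{y-e_1,y}:y\approx x'\big).
\end{equation}
Its constant term is $-\bE\Phi(x)$. Applying $Q_{2j-2}$, we obtain a scalar polynomial. By \eqref{eq:pivB}, it vanishes at the actual values of the variables, and its constant term $Q_{2j}(\Phi(x))$ is not zero. So $b(x)$ is algebraically dependent over the field \eqref{eq:field}.

\smallskip
\noindent\emph{Step 4: counting.}
No two points of $X$ are neighbours. Hence the blocks are disjoint, and the variables $\omega_{y-e_1,y}$ in \eqref{eq:field} belong to no block. Let $N$ be the number of indices $a\subset B_r$. Adjoin the corresponding variables to $\K$ as follows: first those in no block, then the blocks $b(x)$ in order of increasing $x_1$.

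When $b(x)$ is adjoined, the current field already contains the field over which $b(x)$ was shown to be dependent. For the bond model this is because every bond of a block $b(\tilde x)$ contains $\tilde x+e_1$, so it can lie in $\{y_1\le x_1\}$ only if $\tilde x_1<x_1$. Thus each block raises the transcendence degree by at most $|b(x)|-1$. The final field contains $N$ algebraically independent numbers, so
\[
N\le\operatorname{trdeg}_{\mathbb Q}\K+N-|X| .
\]
Since $|X|\ge cM$, this contradicts \eqref{eq:trdeg}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:main}]
On a given cube, the tuples $(\theta,\omega,\bE,s,U)$ of Definition \ref{D:loc} form a compact semi-algebraic set. By Lemma \ref{L:poly} and (F2), there are $m,C_0\ge1$ such that every local solution on $B_{R_0}$ satisfies
\begin{equation}\label{eq:loj1}
\big(\theta\,|U(0)|\,|P(\omega)|\big)^m\le C_0\dft(U).
\end{equation}
Let $\kappa$ be the exponent of (F3) for $P$. Fix an integer $K\ge2nm/\kappa$, and put
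\[
r_i=i(2R_0+2)\quad(1\le i\le K+n),\qquad R=r_{K+n}+R_0 .
\]
By Lemma \ref{L:shell} and (F2), there are $m',C_1\ge1$ such that every local solution on $B_R$ satisfies, for all $i$,
\begin{equation}\label{eq:loj2}
\big(\theta\max_{B_1}|U|\big)^{m'}\le C_1\big(\dft(U)+\max_{S_{r_i}}|U|\big).
\end{equation}
Let $\lambda=\theta^{2m'}/(2C_1)$. If $\eta>\lambda$, we take for $\cB$ the whole space, since then $1\le\lambda^{-2n}\eta^{2n}$.

Assume now that $\eta\le\lambda$, and consider a local solution as in (3) of the lemma. By \eqref{eq:loj2}, each $S_{r_i}$ contains a point $y_i$ with $|U(y_i)|\ge\lambda$. The $K+n$ cubes $y_i+B_{R_0}$ are disjoint and lie in $B_R$. Applying \eqref{eq:loj1} in each of them gives
\[
\big|P(\omega|_{y_i+B_{R_0}})\big|\le t:=\frac{(C_0\eta)^{1/m}}{\theta\lambda}.
\]
At least $K$ of these cubes contain no index from $F$.

Let $\cB$ be the event that $B_R$ contains $K$ disjoint translates of $B_{R_0}$, none containing an index from $F$, on each of which $|P|\le t$. Then (1) and (3) hold. By independence and (F3),
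\[
\PP(\cB)\le|B_R|^K(Ct^\kappa)^K\le C'(\theta\lambda)^{-\kappa K}\eta^{2n},
\]
which gives (2).
\end{proof}

\section{On the lower bound of the weights}\label{S:lower}

This section concerns the bond model. We first supply the case left open in Lemma \ref{L:shell}. It is the reason why two energies require no lower bound on the weights.

\begin{lemma}\label{L:zero}
Let all $\omega_a\ge0$, and let $E\ne E'$ be positive. Let $u,v$ be real, finitely supported functions on $\Z^d$ with $H_\omega u=Eu$, $H_\omega v=E'v$ and $u_a^2=v_a^2$ for every bond $a$. Then $u=v=0$.
\end{lemma}

\begin{proof}
Put $f=u+v$, $g=u-v$, $\alpha=(E+E')/2>0$ and $\beta=(E-E')/2\ne0$. Then
\[
H_\omega f=\alpha f+\beta g,\qquad H_\omega g=\beta f+\alpha g .
\]
Since $f_ag_a=0$ for every bond,
\begin{equation}\label{eq:star}
\text{at two neighbouring sites, $f$ or $g$ takes the same value.}
\end{equation}
In particular, $fg=0$ at every neighbour of a common zero of $f$ and $g$.

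Suppose that $(f,g)\ne0$. Let $\Pi$ be the highest hyperplane $\{x_1=\mathrm{const}\}$ meeting its support, and write $z^\pm=z\pm e_1$. Then $fg=0$ on $\Pi$.

Let $z\in\Pi$ with $f(z)\ne0$, so that $g(z)=0$. A neighbour $y\in\Pi$ of $z$ with $g(y)\ne0$ would have $f(y)=0$, against \eqref{eq:star}. So $g$ vanishes at all neighbours of $z$ other than $z^-$. The equation for $g$ at $z$ becomes $-\omega_{zz^-}g(z^-)=\beta f(z)$. With \eqref{eq:star}, this gives
\begin{equation}\label{eq:below}
\beta f(z)g(z^-)<0,\qquad f(z^-)=f(z).
\end{equation}
Also, the equation for $f$ at $z^+$ gives $\omega_{zz^+}=0$.

After exchanging $f$ and $g$, or changing both signs, we may assume that $\Sigma=\{z\in\Pi:f(z)>0\}$ is not empty. Summing the equation for $f$ over $\Sigma$, we get
\[
\sum_{z\in\Sigma}\ \sum_{y\sim z,\ y\notin\Sigma}\omega_{zy}\big(f(z)-f(y)\big)=\alpha\sum_{z\in\Sigma}f(z)>0 .
\]
The terms with $y=z^\pm$ vanish. So some $z\in\Sigma$ has a neighbour $y\in\Pi$ with $\omega_{zy}>0$ and $f(y)\le0$. If $f(y)<0$, then \eqref{eq:below} shows that $z^-$ and $y^-$ violate \eqref{eq:star}. Hence $f(y)=g(y)=0$.

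It follows that $fg=0$ at $y^-$. By \eqref{eq:star}, applied to $y^-$ and $z^-$,
\begin{equation}\label{eq:alt}
(f,g)(y^-)\in\big\{(f(z),0),\ (0,g(z^-))\big\}.
\end{equation}
The equation for $f$ at $y$ reads $\sum_{w\sim y}\omega_{yw}f(w)=0$, so $f(w)<0$ for some $w\sim y$. By \eqref{eq:alt}, $w\ne y^-$, and therefore $w\in\Pi$. Then \eqref{eq:alt} also holds with $w$ in place of $z$. This is impossible, since $f(w)f(z)<0$ and, by \eqref{eq:below}, $g(w^-)g(z^-)<0$.
\end{proof}

For many energies, some condition on small weights is necessary. Two weak bonds can almost isolate a short segment, and singularities of the kind found in \cite{AW} then persist in every large volume.

\begin{proposition}\label{P:counter}
Consider \eqref{eq:bond} with $d=1$ and weights uniform on $[0,1]$. Let $n\ge10$ and $E_k=1-\cos\frac{k\pi}{n+1}$ for $1\le k\le n$. There is $c>0$ such that, for all $L\ge n$ and all small $\epsilon>0$,
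\[
\PP\big(N_{\Lambda_L}([E_k-\epsilon,E_k+\epsilon])\ge1\text{ for all }k\big)\ge c\,\epsilon^{\,n-1/2}.
\]
\end{proposition}

\begin{proof}
The $E_k$ are the positive eigenvalues of an isolated path with $n$ bonds of weight $1/2$, and they are simple. Write nearby weights as $1/2+\xi+\zeta$, where $\xi$ is even and $\zeta$ is odd under the reflection of the path. The eigenvalues are analytic in $(\xi,\zeta)$ and even in $\zeta$. So they move by $O(|\xi|+|\zeta|^2)$.

Fix such a path in $\Lambda_L$ and a small constant $c'>0$. Require that $|\xi|\le c'\epsilon$, that $|\zeta|^2\le c'\epsilon$, and that the two bonds joining the path to the rest of $\Lambda_L$ have weight at most $c'\epsilon$. Then $H_\omega(\Lambda_L)$ has an eigenvalue within $\epsilon$ of each $E_k$. This event has probability at least $c\,\epsilon^q$, where
\[
q=\lceil n/2\rceil+\tfrac12\lfloor n/2\rfloor+2\le n-\tfrac12 .\qedhere
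\]
\end{proof}

\section{Independence at distinct energies}\label{S:indep}

We deduce Theorem \ref{T:indep} from the case $n=2$ of Theorem \ref{T:main}, following the scheme of \cite{Min,K,T}.

Let $l=\lfloor\sqrt L\rfloor$. Choose a family $\mathcal C$ of disjoint translates of $\Lambda_l$ in $\Lambda$ that covers all but a fraction $O(l/L)$ of the sites. Each $\Lambda'\in\mathcal C$ carries its own periodic operator. For the bond model, the bond leaving $x$ in the direction $e_i$ keeps the weight $\omega_{x,x+e_i}$ when it wraps around. These operators are independent. For $\Lambda'\in\mathcal C\cup\{\Lambda\}$, put
\[
\xi^E_{\Lambda'}(h)=\operatorname{tr}h\big(|\Lambda|(H_\omega(\Lambda')-E)\big),
\]
so that $\xi_\Lambda^E=\Xi^E_\Lambda$.

\begin{lemma}\label{L:cut}
If $E$ is in the localized regime and $h\in C_c(\R)$, then
\[
\lim_{L\to\infty}\EE\Big|\Xi^E_\Lambda(h)-\sum_{\Lambda'\in\mathcal C}\xi^E_{\Lambda'}(h)\Big|=0 .
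\]
\end{lemma}

\begin{proof}
Suppose that $|h(t)|\le C_h(1+t^2)^{-1}$. Use \eqref{eq:wegner} in a fixed neighbourhood of $E$, and the decay of $h$ outside it. This gives
\begin{equation}\label{eq:L1}
\EE\,\xi^E_{\Lambda'}(|h|)\le C\frac{|\Lambda'|}{|\Lambda|}\Big(\|h\|_{L^1}+\frac{C_h}{|\Lambda|}\Big).
\end{equation}
The functions $h_\zeta(t)=\Ima(t-\zeta)^{-1}$, with $\Ima\zeta>0$, span a dense subspace of $L^1(\R)$. By \eqref{eq:L1}, it suffices to treat $h=h_\zeta$. With $z=E+\zeta/|\Lambda|$, we have
\[
\xi^E_{\Lambda'}(h_\zeta)=\frac1{|\Lambda|}\sum_{x\in\Lambda'}\Ima G_{\Lambda'}(x,x;z).
\]
By \eqref{eq:L1} and translation invariance on the torus, $\EE\Ima G_{\Lambda'}(x,x;z)$ is bounded uniformly in $L$, $\Lambda'$ and $x$. So the uncovered sites, and the sites within distance $\sqrt l$ of the inner boundary $\partial\Lambda'$ of their cube, contribute $o(1)$.

For any other site $x\in\Lambda'\in\mathcal C$, the resolvent identity gives
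\[
|G_\Lambda(x,x;z)-G_{\Lambda'}(x,x;z)|\le\frac C{\Ima z}\sum_{y\in\partial\Lambda'}|G_{\Lambda'}(y,x;z)| .
\]
Since $|G|\le(\Ima z)^{\tau-1}|G|^\tau$, the bound \eqref{eq:loc} shows that the right side has expectation at most $CL^{3d}e^{-\gamma\sqrt l}$. This tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:indep}]
By Lemma \ref{L:cut}, we may replace each $\Xi^{E_k}_\Lambda$ by $\sum_{\Lambda'\in\mathcal C}\xi^{E_k}_{\Lambda'}$. Both terms in the theorem then become products over $\mathcal C$ of numbers in $[0,1]$.

Fix $\Lambda'\in\mathcal C$ and set $Y_k=1-\exp(-\xi^{E_k}_{\Lambda'}(h_k))$. Then $0\le Y_k\le\min\{1,N_{\Lambda'}(I_k)\}$, where $I_k$ is an interval of length $O(L^{-d})$ around $E_k$. In the difference below, the terms of order zero and one in the $Y_k$ cancel. Theorem \ref{T:main} for two sets and \eqref{eq:wegner} therefore give
\begin{align*}
\Big|\EE\prod_k(1-Y_k)-\prod_k\EE(1-Y_k)\Big|&\le2^n\max_{k\ne k'}\big(\EE(Y_kY_{k'})+\EE Y_k\,\EE Y_{k'}\big)\\
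&\le C(l/L)^{2d}.
\end{align*}
There are $O((L/l)^d)$ cubes in $\mathcal C$. Hence the two products differ by $O((l/L)^d)$, which tends to zero.
\end{proof}

\end{document}
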